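\documentclass{article}
\usepackage{amssymb,amsmath}

\newcounter{punct}[section]
\renewcommand{\thepunct}{\thesection.\arabic{punct}}
\newcommand{\punct}[1]{\par\medskip\refstepcounter{punct}{\bf\boldmath\thepunct. #1}\ }
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\GG{\overline G}\def\cR{\mathcal R}\def\cE{\mathcal E}
\def\Ams{\mathrm{Ams}}\def\Mar{\mathrm{Mar}}\def\Ex{\mathrm{Ex}}
\def\Diff{\mathrm{Diff}}\def\Homeo{\mathrm{Homeo}}
\def\osc{\mathop{\mathrm{osc}}\nolimits}
\def\epsilon{\varepsilon}\def\phi{\varphi}\def\kappa{\varkappa}
\def\le{\leqslant}\def\ge{\geqslant}\def\la{\langle}\def\ra{\rangle}
\def\sm{\par\smallskip}
\def\qed{\hfill$\square$\sm}\def\rem{\hfill$\boxtimes$\sm}

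\begin{document}

\begin{center}
\Large\bf
Groups of volume-preserving homeomorphisms,\\ double cosets, and unitary representations
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small Let $M$ be a closed simply connected manifold of dimension $d\ge3$ with a volume form. Let $\GG$ be the uniform closure of the identity component of the group of volume-preserving diffeomorphisms. For $d\ne4$ this is the identity component of the group of all volume-preserving homeomorphisms. We classify all continuous unitary representations of $\GG$. They are direct sums of irreducible ones, and the irreducible ones are the spaces of tensors over $L^2(M)\ominus\C$ with a given Young symmetry. In particular, $\GG$ has type I and Kazhdan's property (T). The main step shows that every representation extends to the group of all measurable measure-preserving transformations of $M$. It rests on a Mautner phenomenon that makes submanifolds of codimension two invisible to representations.}

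\section{Statement of results}

The problem is described in Subsect.~\ref{ss:intro}, and the theorems are stated in Subsect.~\ref{ss:ext}--\ref{ss:class}. Their limits and the related literature are discussed in Subsect.~\ref{ss:sharp}--\ref{ss:history}.

\punct{Introduction.}\label{ss:intro}
Let $M$ be a closed connected smooth manifold of dimension $d$ with a volume form $\omega$, and let $\mu$ be the corresponding measure, $\mu(M)=1$. The group $\Homeo(M,\mu)$ of measure-preserving homeomorphisms with the uniform topology is the Polish group of Oxtoby and Ulam \cite{OU}. It acts in $L^2(M)$ and in tensor powers of this space. {\it What other unitary representations does it have?}

The study of unitary representations of groups of transformations of manifolds began in the 1970s \cite{Is1,Is2,VGG}. The classification theorems known to us in the volume-preserving case require either a vector fixed by a prescribed large subgroup, or continuity with respect to convergence in measure. We make neither assumption, and obtain a complete answer for the identity component when $M$ is simply connected and $d\ge3$. For $d=4$ the answer concerns the closure of the smooth subgroup.

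We use the scheme that Neretin \cite{N} applied to $\mathrm{GL}(\infty)$ over a finite field:

\sm --- continuity gives a dense set of vectors fixed by small subgroups;

\sm --- by a Mautner phenomenon, these vectors have more invariance than was assumed;

\sm --- the operators attached to double cosets represent a category, and a central subsemigroup of this category controls the answer.\sm

In \cite{N} the small subgroups are open, and the double cosets are described by linear algebra. Our group is connected, and its small subgroups are stabilizers of fine cell decompositions. A double coset records the mutual position of two such decompositions, including all knotting and linking of cells. We show that {\it a representation retains only the volumes of the intersections of cells}.

\punct{Notation.}
For an open set $U\subset M$, let $\Diff(U)$ be the group of time-one maps of smooth isotopies with compact support in $U$. Let $G(U)$ be the subgroup obtained from $\omega$-preserving isotopies. Put $G=G(M)$, and let $\GG$ be its closure in $\Homeo(M,\mu)$. We fix a Riemannian metric and write $\|g\|=\max_x\mathrm{dist}(gx,x)$. {\it The groups $G(U)$ and $\GG$ always carry the uniform topology.} Balls in $M$ are smoothly embedded.

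By $\Ams(U)$ we denote the group of all measure-preserving transformations of $(U,\mu)$, modulo null sets. It acts in $L^2(U)$ by $f\mapsto f\circ g^{-1}$, and carries the {\it weak topology} induced by the strong operator topology. Uniform convergence implies weak convergence. Put $L^2_0=L^2(M)\ominus\C$.

A {\it representation} in a Banach space is a strongly continuous homomorphism to the group of surjective linear isometries.

Except in Theorem~\ref{th:local} and Subsect.~\ref{ss:sharp}, {\it $M$ is closed and simply connected, and $d\ge3$.}

\sm{\sc Remark.} For $d\ne4$, the group $\GG$ is the whole identity component $\Homeo_0(M,\mu)$. This follows from two known facts. First, for $d\ne4$, a volume-preserving homeomorphism isotopic to the identity is a uniform limit of volume-preserving diffeomorphisms (\cite{Mun,Si} for $d=3$, \cite{Mu} for $d\ge5$). Hence $\GG$ is a normal subgroup of $\Homeo_0(M,\mu)$. Second, $\Homeo_0(M,\mu)$ is simple if $d\ge3$ and $H_1(M;\R)=0$, see Fathi \cite{Fa}. \rem

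\punct{The extension theorem.}\label{ss:ext}
This is the main result.

\begin{theorem}\label{th:ext}
Every representation of $\GG$, or of $G$, in a reflexive Banach space has a unique extension to a representation of $\Ams(M)$.
\end{theorem}

There is a local version, which applies in a chart of an arbitrary manifold.

\begin{theorem}\label{th:local}
Let $d\ge3$, and equip $\R^d$ with a volume form. Let $\Omega$, $\Omega'$ be open cubes with $\overline\Omega\subset\Omega'$. For every representation of $G(\Omega')$ in a reflexive Banach space, the restriction to $G(\Omega)$ has a unique extension to $\Ams(\Omega)$.
\end{theorem}

\punct{Multiplication of double cosets.}
Let $\alpha=\{A_i\}$ be a finite family of disjoint nonempty connected open sets of total measure 1. Put $K_\alpha=\prod G(A_i)$. For a unitary representation $\rho$ of $\GG$ in $H$, let $H_\alpha$ be the space of $K_\alpha$-fixed vectors and $P_\alpha$ the orthogonal projection onto it.

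Let $\beta=\{B_j\}$ be another such family. Denote by $\Pi(\alpha,\beta)$ the polytope of nonnegative matrices with row sums $\mu(A_i)$ and column sums $\mu(B_j)$. A double coset $K_\alpha gK_\beta$ determines the matrix
$$
m(g)=\bigl(\mu(A_i\cap gB_j)\bigr)\in\Pi(\alpha,\beta).
$$
Define a product $\Pi(\alpha,\beta)\times\Pi(\beta,\gamma)\to\Pi(\alpha,\gamma)$ by
$$
(m\star n)_{ik}=\sum_j m_{ij}\,n_{jk}/\mu(B_j).
$$

\begin{theorem}\label{th:mult}
There are weakly continuous maps $\widehat\rho_{\alpha\beta}$ from $\Pi(\alpha,\beta)$ to contractions $H_\beta\to H_\alpha$ such that

\sm{\rm a)} $P_\alpha\rho(g)|_{H_\beta}=\widehat\rho_{\alpha\beta}(m(g))$ for $g\in\GG$;

\sm{\rm b)} $\widehat\rho_{\alpha\beta}(m)\,\widehat\rho_{\beta\gamma}(n)=\widehat\rho_{\alpha\gamma}(m\star n)$ and $\widehat\rho_{\alpha\beta}(m)^*=\widehat\rho_{\beta\alpha}(m^t)$.
\end{theorem}

\punct{The classification and its consequences.}\label{ss:class}
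For a Young diagram $\lambda$ with $n\ge0$ boxes, let $V_\lambda$ be the corresponding irreducible representation of the symmetric group $S_n$. Let $\rho_\lambda$ be the natural representation in
$$
\mathrm{Hom}_{S_n}\bigl(V_\lambda,(L^2_0)^{\otimes n}\bigr).
$$

\begin{theorem}\label{th:class}
The representations $\rho_\lambda$ of $\GG$ are irreducible and pairwise inequivalent. Every unitary representation of $\GG$ is a direct sum of such representations. In particular, $\GG$ has type {\rm I}.
\end{theorem}

\begin{corollary}\label{cor:T}
The group $\GG$ has property {\rm(T)}. More precisely, there are a finite set $F\subset G$ and $\epsilon>0$ with the following property. If a unitary representation has a unit vector $v$ with $\|\rho(g)v-v\|<\epsilon$ for all $g\in F$, then it has a nonzero fixed vector.
\end{corollary}

\begin{corollary}\label{cor:sets}
Let $\nu$ be a $\GG$-quasi-invariant Borel probability measure on the space of closed subsets of $M$. Then $\nu$-almost every subset is finite or equal to $M$.
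\end{corollary}

Thus there are no such measures on knots, surfaces, or Cantor sets.

\punct{The role of the hypotheses.}\label{ss:sharp}
Neither hypothesis on $M$ can be omitted from Theorem~\ref{th:ext}.

\sm 1) {\sc The torus.} For $M=\R^d/\Z^d$, let $\widetilde g$ be a lift of $g$. The mass flow gives a continuous character
$$
g\mapsto\exp\Bigl(2\pi i\int_M(\widetilde g(x)-x)_1\,d\mu\Bigr).
$$
It equals $-1$ on each shear $(x_1,x')\mapsto(x_1+\chi(x'),x')$ with $\int\chi=1/2$. These shears can have supports of arbitrarily small volume.

\sm 2) {\sc The sphere $S^2$.} Take a flat unitary line bundle on $\C\setminus\{0,1\}$ with monodromy $-1$ around $0$. Pull it back to quadruples of distinct points by the cross-ratio that vanishes at $z_1=z_2$. Transport along isotopies defines a representation in the $L^2$-sections, of the `anyon' type of \cite{GMS}. A Dehn twist in a thin annulus about the equator is weakly close to the identity. However, it multiplies sections by $-1$ on the quadruples with $z_1,z_2$ north of the annulus and $z_3,z_4$ south of it.\sm

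We do not classify the representations for surfaces or for manifolds with nontrivial fundamental group. For $d=4$ we do not treat homeomorphisms outside $\GG$.

\punct{Earlier work.}\label{ss:history}
{\sc A. Diffeomorphism groups.} The closest work is that of Ismagilov \cite{Is1,Is2,Is3}. He applied double cosets to representations having fixed vectors, and studied completions of groups of volume-preserving diffeomorphisms in weak topologies. For representations in functions of finitely many points, see also Vershik, Gelfand, and Graev \cite{VGG}. Theorem~\ref{th:ext} shows that, for our manifolds, weak continuity already follows from continuity in the uniform topology.

\sm{\sc B. The group $\Ams$.} Its category of double cosets and its irreducible representations were found by Neretin \cite{N1}, \cite[Sect.~VIII.4]{N2}. Ibarluc\'{\i}a \cite{Ib} proved that $\Ams$ has property (T), and noted that the description of arbitrary representations needs an additional argument. We therefore include a full proof in Section~\ref{s:class}, without claiming the list for $\Ams$ as new. Property (T) for $\Ams$ does not formally give Corollary~\ref{cor:T}, where the Kazhdan set consists of diffeomorphisms.

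\sm{\sc C. Other Polish groups.} The classifications of Tsankov \cite{Ts} and of Barritault, Jahel, and Joseph \cite{BJJ} rely on open subgroups. Megrelishvili \cite{Me} proved that $\Homeo_+[0,1]$ has no nontrivial representations in reflexive spaces. Theorem~\ref{th:ext} is an analog in the presence of an invariant measure. The contrast between $d=2$ and $d\ge3$ resembles the one found by Shnirelman \cite{Sh} for the $L^2$-geometry of $G$.

\punct{Plan of the proofs.}
Section~\ref{s:mautner} contains the Mautner argument. Theorems~\ref{th:ext} and \ref{th:local} are proved in Section~\ref{s:ext}, Theorems~\ref{th:mult} and \ref{th:class} in Section~\ref{s:class}, and the corollaries in Section~\ref{s:cor}.

\section{The Mautner phenomenon and removable submanifolds}\label{s:mautner}

The aim of this section is Proposition~\ref{pr:removal}. Here and in Section~\ref{s:ext}, $\rho$ is a representation of $G$ in a reflexive Banach space.

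\punct{Correction of volumes.}
We use Moser's theorem in two forms, see \cite{Mo,Ba}. Let $U$ be open and connected.

\sm(M1) If $\omega_1$ is a positive volume form, and $\omega_1-\omega$ has compact support in $U$ and integral $0$, then $f^*\omega_1=\omega$ for some $f\in\Diff(U)$.

\sm(M2) An $\omega$-preserving element of $\Diff(U)$ belongs to $G(U)$.

\begin{lemma}\label{l:move}
Let $U$ be open and connected, and let $C\subset U$ be compact with $U\setminus C$ connected. Let $V_1,\dots,V_l\subset U$ be disjoint connected open sets, and let $f_0\in\Diff(U)$ send $C$ into $\bigcup V_i$. Put $C_i=C\cap f_0^{-1}V_i$. If $\mu(C_i)<\mu(V_i)$ for all $i$, then some $f\in G(U)$ sends each $C_i$ into $V_i$.
\end{lemma}

{\sc Proof.} By the inequalities, there is a volume form $\omega_1$ that equals $(f_0)_*\omega$ near $f_0(C)$, equals $\omega$ outside a compact subset of $\bigcup V_i$, and gives each $V_i$ the volume $\mu(V_i)$. By (M1), $f_1^*\omega=\omega_1$ for some $f_1\in\prod\Diff(V_i)$. Then $(f_1f_0)^*\omega-\omega$ has compact support in $U\setminus C$. By (M1) again, $f=f_1f_0f_2$ preserves $\omega$ for some $f_2\in\Diff(U\setminus C)$. Now apply (M2). \qed

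The following consequence is well known.

\begin{lemma}\label{l:dense}
For a connected open set $U$, the group $G(U)$ is dense in $\Ams(U)$.
\end{lemma}

{\sc Proof.} Let $\sigma\in\Ams(U)$. Take finitely many disjoint open balls $A_i\subset U$ of small diameter that fill nearly all the volume. Put $m_{ij}=\mu(A_i\cap\sigma A_j)$. For $m_{ij}>0$, choose disjoint connected open sets $V_{ij}\subset A_i$ of volumes $m_{ij}$, and disjoint closed balls $a_{ij}\subset A_j$ of slightly smaller volumes. Lemma~\ref{l:move} gives $g\in G(U)$ with $g(a_{ij})\subset V_{ij}$. The matrix elements of $g$ approximate those of $\sigma$ on any prescribed finite family of continuous compactly supported functions. \qed

\punct{Lifting an isotopy from a plane.}\label{ss:lift}
Use coordinates $(y,t)\in\R^j\times\R^{d-j}$, $t=(t_1,t')$, in which $\omega$ has constant density. Such coordinates are obtained from arbitrary ones by replacing $t_1$ with the integral of the density from $0$ to $t_1$. This preserves $y$ and the plane $t=0$.

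Let $\phi_s$ be a compactly supported isotopy of $\R^j$, with velocity field $v_s$ and Jacobian $J_s$. Take a smooth function $b(t)$ supported in $|t|<\kappa$ and equal to $t_1$ for $|t|\le\kappa/2$. The field
\begin{equation}\label{eq:lift}
\frac{\partial b}{\partial t_1}(t)\,v_s(y)-b(t)\,\mathrm{div}\,v_s(y)\,\frac{\partial}{\partial t_1}
\end{equation}
has zero divergence. We call its flow the {\it lift of width $\kappa$}. As long as a trajectory stays in $|t|\le\kappa/2$, it is given by
\begin{equation}\label{eq:traj}
(y,t_1,t')\mapsto\bigl(\phi_s(y),\,t_1/J_s(y),\,t'\bigr).
\end{equation}

\punct{The Mautner phenomenon.}
The next lemma realizes any motion of a hyperplane within itself by a transformation that $\rho$ hardly notices. Fix a chart $(-3,3)^d$ as above with $j=d-1$, and put $Y=(-1,1)^{d-1}$.

\begin{lemma}\label{l:mautner}
Let $\phi\in\Diff(Y)$. Every strong neighborhood of the unit operator contains an operator $\rho(h)$, where $h\in G$ is supported in $Y\times(-1,1)$ and $h(y,0)=(\phi(y),0)$.
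\end{lemma}

{\sc Proof.} Replacing $\rho$ by a finite multiple, we need consider only one vector $\xi$. Let $\epsilon>0$.

For small $r>0$, divide $\R^{d-1}$ into the cubes $c$ of the lattice $r\Z^{d-1}$. Let $K$ be the group of all $g\in G$ that are supported in $(-2,2)^{d-1}\times(-r,r)$ and preserve each column $c\times(-r,r)$. If $r$ is small enough, then $\|\rho(g)\xi-\xi\|\le\epsilon$ for all $g\in K$. The closed convex hull of $\rho(K)\xi$ is weakly compact. By the Ryll-Nardzewski fixed point theorem, it contains a $K$-fixed vector $\eta$, and $\|\eta-\xi\|\le\epsilon$. (In a Hilbert space, take the vector of least norm.)

The open cubes $S_p=p+(-r,r)^{d-1}$, $p\in r\Z^{d-1}$, cover $Y$. By fragmentation of isotopies (see \cite{Ba}), we can write $\phi=\phi_1\cdots\phi_n$, where $\phi_k$ is the time-one map of an isotopy supported in a compact set $L_k\subset Y\cap S_{p_k}$.

Fix $k$ and write $p=p_k$. Choose an open ball $B$ around $(p,0)$ so small that $\|\rho(g)\eta-\eta\|<\epsilon/n$ for all $g\in G$ supported in $B$. Let $\theta\in C_c^\infty(S_p)$ equal $1$ on a cube centered at $p$ and containing $L_k$. The field $-\theta(y)(y-p)$ is tangent to all hyperplanes of the lattice, because those meeting $S_p$ pass through $p$. By (\ref{eq:lift}), the lift $a_s$ of its flow, of width $r$, belongs to $K$.

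For large $s$, the element $a=a_s$ sends $L_k\times\{0\}$ into $B$. Hence it sends $L_k\times[-\kappa,\kappa]$ into $B$ for some $0<\kappa<1$. Let $h_k$ be the lift of $\phi_k$ of width $\kappa$. Then $ah_ka^{-1}$ is supported in $B$. Since $a$ fixes $\eta$,
$$
\|\rho(h_k)\eta-\eta\|=\|\rho(ah_ka^{-1})\eta-\eta\|<\epsilon/n.
$$
The product $h=h_1\cdots h_n$ induces $\phi$ on the hyperplane, and $\|\rho(h)\xi-\xi\|<3\epsilon$. \qed

\punct{Removable submanifolds.}
For an open set $O$, let $\Ex(O)\subset G(O)$ be the group generated by the flows of fields $v$ with $\iota_v\omega=d\beta$, where $\beta$ is a $(d-2)$-form with compact support in $O$. Let $\cR(O)$ be the strong closure of $\rho(\Ex(O))$ in the group of surjective isometries. These groups have the following properties.

\sm(R1) $f\,\Ex(O)f^{-1}=\Ex(fO)$ for $f\in G$.

\sm(R2) If $O=\bigcup O_i$, then the groups $\cR(O_i)$ topologically generate $\cR(O)$. To see this, split $\beta$ by a partition of unity and use the product formula for the flow of a sum of vector fields.

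\sm(R3) If $H_1(O;\R)=0$, then $\rho(G(O))\subset\cR(O)$. Indeed, $H_c^{d-1}(O;\R)=0$, so every compactly supported divergence-free field is of the above kind. Also, the flow of a time-dependent field is a uniform limit of products of autonomous flows.

\begin{proposition}\label{pr:removal}
Let $Z\subset O$ be a smooth submanifold of codimension at least $2$ that is closed in $O$. Then $\cR(O\setminus Z)=\cR(O)$.
\end{proposition}

{\sc Proof.} Let $z\in Z$. Choose a chart in $O$ centered at $z$, as in Lemma~\ref{l:mautner}, in which $Z$ lies in $\{y_1=t=0\}$. Choose $\phi\in\Diff(Y)$ with $\phi^{-1}(0)\notin\{y_1=0\}$. The lemma gives a net $h_\iota$ with $\rho(h_\iota)\to1$.

The set $h_\iota(Z)$ does not depend on $\iota$ and does not contain $z$. So $O_z=O\setminus h_\iota(Z)$ is a fixed open neighborhood of $z$. For $u\in\cR(O_z)$, (R1) gives
$$
\rho(h_\iota)^{-1}u\,\rho(h_\iota)\in\cR(O\setminus Z).
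$$
Passing to the limit, we get $\cR(O_z)\subset\cR(O\setminus Z)$. The sets $O_z$ together with $O\setminus Z$ cover $O$, and (R2) completes the proof. \qed

\section{Sets of small volume and the extension theorem}\label{s:ext}

We show that $\cR(O)$ almost fixes a given vector, first when $O$ is a thin neighborhood of a graph, and then for successively larger sets.

\punct{Oscillation.}
Fix a vector $\xi$ and $\epsilon>0$. Put
$$
|g|=\|\rho(g)\xi-\xi\|,\qquad
\osc(O)=\sup_{g\in\Ex(O)}|g|=\sup_{u\in\cR(O)}\|u\xi-\xi\|.
$$
Then $|gh|\le|g|+|h|$ and $|g^{-1}|=|g|$. Choose $r>0$ such that
\begin{equation}\label{eq:r}
\|g\|\le2r\quad\Longrightarrow\quad|g|\le\epsilon.
\end{equation}
Fix a smooth triangulation of $M$ with simplices of diameter less than $r$. Denote its $j$-skeleton by $X_j$ and its open $d$-simplices by $\Delta_i$.

\begin{lemma}\label{l:compare}
Let $Z\subset O$ be as in Proposition~{\rm\ref{pr:removal}}, and let $N$ be open. Suppose that each compact subset of $O\setminus Z$ is sent into $N$ by some $f\in G$ with $|f|\le\epsilon$. Then $\osc(O)\le\osc(N)+2\epsilon$.
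\end{lemma}

{\sc Proof.} By Proposition~\ref{pr:removal}, $\osc(O)=\osc(O\setminus Z)$. Each $g\in\Ex(O\setminus Z)$ belongs to $\Ex(O')$ for some $O'$ relatively compact in $O\setminus Z$. If $f(O')\subset N$, then $fgf^{-1}\in\Ex(N)$, and so $|g|\le\osc(N)+2|f|$. \qed

\punct{The one-dimensional skeleton.}

\begin{lemma}\label{l:graph}
The graph $X_1$ has an open neighborhood $N$ with $\osc(N)\le3\epsilon$.
\end{lemma}

{\sc Proof.} Let $B$ be an open ball of diameter less than $r$, so that $\osc(B)\le\epsilon$. We first check that some element of $\Diff(M)$ sends $X_1$ into $B$.

For $d=3$, the manifold $M$ is diffeomorphic to $S^3$ by Perelman's theorem (see \cite{MT}), and the claim is clear. For $d\ge4$, move small disjoint balls around the vertices into $B$. The rest of the graph consists of disjoint arcs in the complement of these balls, which is simply connected. The arcs are therefore homotopic, relative to their ends, to disjoint arcs in $B$. Since $d\ge4$, a generic such homotopy is an isotopy, and it extends to $M$.

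Now $\mu(X_1)=0$ and $M\setminus X_1$ is connected. So Lemma~\ref{l:move} gives $f\in G$ with $f(X_1)\subset B$. Apply Proposition~\ref{pr:removal} to the vertices, and then to the open edges. Together with (R3), this gives
$$
\rho(f)\in\cR(M)=\cR(M\setminus X_1).
$$
Hence there is $g\in\Ex(M\setminus X_1)$ such that $h=fg^{-1}$ satisfies $|h|\le\epsilon$. Since $h(X_1)=f(X_1)\subset B$, we can take $N=h^{-1}(B)$. \qed

\punct{Higher skeleta.}

\begin{lemma}\label{l:skeleton}
Let $2\le j\le d-1$, and let $N$ be an open neighborhood of $X_{j-1}$. Then $X_j$ has an open neighborhood $W$ with $\osc(W)\le\osc(N)+2\epsilon$.
\end{lemma}

{\sc Proof.} Identify the interior of each $j$-simplex $F$ with $\R^j$ in such a way that $F\setminus\{|y|<1\}\subset N$. Extend $y$ near $\{|y|\le3\}$ to coordinates $(y,t)$ as in Subsect.~\ref{ss:lift}. For small $\kappa$, the tubes
$$
T_F=\{|y|\le3,\ |t|\le\kappa\}
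$$
are disjoint, have diameter less than $2r$, and meet $X_j$ only along $t=0$. We may also assume that their parts $1\le|y|\le3$ lie in $N$. Put
$$
W=\Bigl(N\setminus\bigcup_FT_F\Bigr)\cup\bigcup_F\{|y|\le3,\ |t|<\kappa/4\},
\qquad
Z=\bigcup_F\{y=0,\ |t|<\kappa/4\}.
$$
Then $W$ is an open neighborhood of $X_j$, and $Z$ is a closed submanifold of $W$ of codimension $j\ge2$.

Let $C\subset W\setminus Z$ be compact. Choose $0<c<1$ such that $|y|^j\ge c$ on every $C\cap T_F$. There is an increasing diffeomorphism $\psi$ of $(0,\infty)$, equal to the identity near $0$ and on $[3,\infty)$, such that
$$
\psi(c)=1,\qquad\psi'\ge1/2\ \text{ on }[c,\infty).
$$
Consider the radial isotopy of $\R^j$ that replaces $u=|y|^j$ by $(1-s)u+s\psi(u)$. Its Jacobian is $1-s+s\psi'(u)$, which is at least $1/2$ for $u\ge c$.

Let $f_F$ be the time-one map of its lift of width $\kappa$. By (\ref{eq:traj}), trajectories starting in $C\cap T_F$ stay in $|t|<\kappa/2$ and end in $\{1\le|y|\le3\}$. Thus $f=\prod f_F$ sends $C$ into $N$, and $\|f\|\le2r$. It remains to use (\ref{eq:r}) and Lemma~\ref{l:compare}. \qed

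By induction, $X_{d-1}$ has an open neighborhood $W$ with $\osc(W)\le(2d-1)\epsilon$. Choose closed balls $B_i$ with $\Delta_i\setminus W\subset B_i\subset\Delta_i$, and put
$$
\delta=\min_i\mu(\Delta_i\setminus B_i)>0.
$$

\punct{Complements of unions of balls.}

\begin{lemma}\label{l:small}
Let $A$ be a finite union of disjoint closed balls in $\bigcup\Delta_i$, and let $\mu(M\setminus A)<\delta$. Then $\osc(M\setminus A)\le(2d+1)\epsilon$.
\end{lemma}

{\sc Proof.} We have $\mu(A\cap\Delta_i)>\mu(B_i)$. Join the balls of $A\cap\Delta_i$ into a connected set by disjoint smooth arcs in $\Delta_i$ that meet $A$ only at their ends. The union $Z$ of all the open arcs is a closed submanifold of $M\setminus A$ of codimension $d-1\ge2$.

Let $C$ be a compact set disjoint from $A\cup Z$. One component $V_i$ of $\Delta_i\setminus C$ contains $A\cap\Delta_i$, so $\mu(V_i)>\mu(B_i)$. Lemma~\ref{l:move} gives $f_i\in G(\Delta_i)$ with $f_i(B_i)\subset V_i$. Put $f=\prod f_i^{-1}$. Then $f(C)$ misses every $B_i$, and therefore lies in $W$. Also $\|f\|\le r$. Apply Lemma~\ref{l:compare}. \qed

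\punct{Factorization of weakly small diffeomorphisms.}

\begin{lemma}\label{l:factor}
Let $g\in G$ satisfy
\begin{equation}\label{eq:weak}
\sum_i\mu(\Delta_i\setminus g^{-1}\Delta_i)<\delta.
\end{equation}
Then $g=kh$, where $k\in\prod G(\Delta_i)$ and $h\in G(M\setminus A)$ for some $A$ as in Lemma~{\rm\ref{l:small}}.
\end{lemma}

{\sc Proof.} By the Vitali covering theorem, there are disjoint closed balls in the open sets $\Delta_i\cap g^{-1}\Delta_i$, say $n$ in total, whose union $A^+$ satisfies $\mu(M\setminus A^+)<\delta$. Shrink them slightly to get $A\subset\mathrm{int}\,A^+$ with the same inequality.

Let $\cE$ be the space of orientation-preserving embeddings $A^+\to M$, with the smooth topology. Let $\cE_0$ consist of the embeddings that send $A^+\cap\Delta_i$ into $\Delta_i$ for every $i$. Taking differentials at the centers identifies $\cE$, up to weak homotopy equivalence, with a bundle over the space of ordered $n$-tuples of distinct points of $M$. Its fiber is the connected group $\mathrm{GL}^+(d,\R)^n$. The space $\cE_0$ is identified with the restriction of this bundle to a connected subset of the base.

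The base is obtained from $M^n$ by deleting diagonals of codimension $d\ge3$, so it is simply connected. Consequently $\cE_0$ is path connected, and $\pi_1(\cE_0)\to\pi_1(\cE)$ is surjective.

Let $g_s$ be an isotopy from $1$ to $g$. The path $g_s|_{A^+}$ has both ends in $\cE_0$. It is therefore homotopic, with fixed ends, to a path in $\cE_0$. Extend the latter to an isotopy $k_s\in\prod\Diff(\Delta_i)$. Restriction of diffeomorphisms to $A^+$ has the homotopy lifting property (Palais \cite{Pa}). Hence $k_1^{-1}g$ is isotopic to $1$ through diffeomorphisms fixing $A^+$ pointwise. In particular, $k_1^{-1}g\in\Diff(M\setminus A)$.

Since $k_1=g$ on $A^+$, the form $k_1^*\omega-\omega$ has compact support in $\bigcup(\Delta_i\setminus A)$. Its integral over each connected set $\Delta_i\setminus A$ is zero. By (M1), $k=k_1f$ preserves $\omega$ for some $f\in\prod\Diff(\Delta_i\setminus A)$. Then $h=f^{-1}k_1^{-1}g$ lies in $\Diff(M\setminus A)$ and preserves $\omega$. Apply (M2) to $k$ and $h$. \qed

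\punct{Proofs of Theorems~\ref{th:ext} and \ref{th:local}.}
Let $g$ satisfy (\ref{eq:weak}), and write $g=kh$ as above. The set $M\setminus A$ is simply connected. By (R3), Lemma~\ref{l:small}, and (\ref{eq:r}),
$$
\|\rho(g)\xi-\xi\|\le|k|+|h|\le(2d+2)\epsilon.
$$
Condition (\ref{eq:weak}) defines a weak neighborhood of the identity. Since $\xi$ and $\epsilon$ are arbitrary, $\rho$ is continuous on $G$ in the weak topology.

By Lemma~\ref{l:dense}, each $\sigma\in\Ams(M)$ is a weak limit of elements $g_n\in G$. The sequences $\rho(g_n)$ and $\rho(g_n^{-1})$ are strongly Cauchy, and their limits define the unique continuous extension. If $\rho$ was given on $\GG$, the extension agrees with it, since both are continuous on $\GG$ and they coincide on $G$. This proves Theorem~\ref{th:ext}.

For Theorem~\ref{th:local}, triangulate the closed cube $\overline\Omega$. In Lemma~\ref{l:mautner}, Proposition~\ref{pr:removal}, and Lemmas~\ref{l:compare}--\ref{l:skeleton}, replace $M$ by $\Omega'$. The graph $X_1$ is now moved into a small ball by a homothety, cut off inside $\Omega'$. In Lemmas~\ref{l:small} and \ref{l:factor} and in the two preceding paragraphs, replace $M$ by $\Omega$. All isotopies are taken with compact support, and the arguments are otherwise unchanged. \qed

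\section{Multiplicativity and the list of representations}\label{s:class}

By Theorem~\ref{th:ext}, we may now regard a unitary representation $\rho$ as a representation of $\Ams=\Ams(M)$. By Lemma~\ref{l:dense}, this does not change its invariant subspaces or intertwining operators.

\punct{Proof of Theorem~\ref{th:mult}.}
We follow \cite{N1,N2}. Allow $\alpha=\{A_i\}$ to be any finite partition into measurable sets of positive measure. Put $\overline K_\alpha=\prod\Ams(A_i)$, and let $H_\alpha$ be its space of fixed vectors. For connected open $A_i$ this agrees with the earlier definition, by Lemma~\ref{l:dense}. Every weak neighborhood of $1$ contains some $\overline K_\alpha$. The convex hull argument of Lemma~\ref{l:mautner} shows that $\bigcup H_\alpha$ is a dense subspace of $H$.

Let $\Mar$ be the semigroup of {\it Markov operators}, that is, positivity-preserving operators $T$ in $L^2(M)$ with $T1=T^*1=1$. It contains $\Ams$, and its product is separately continuous in the weak operator topology. Put
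$$
m_\alpha(T)=\bigl(\la T1_{A_j},1_{A_i}\ra\bigr)\in\Pi_\alpha:=\Pi(\alpha,\alpha).
$$
Sets of equal measure are isomorphic. Hence $m_\alpha$ induces a bijection from $\overline K_\alpha\backslash\Ams/\overline K_\alpha$ onto $\Pi_\alpha$. In particular, $\Ams$ is dense in $\Mar$.

For $\xi,\eta\in H_\alpha$, we can thus write $\la\rho(g)\xi,\eta\ra=\Phi(m_\alpha(g))$. The function $\Phi$ is continuous, because a matrix close to $m_\alpha(g)$ is realized by changing $g$ on a set of small measure. So $\rho$ extends to a weakly continuous map from $\Mar$ to contractions of $H$. By separate continuity,
$$
\rho(ST)=\rho(S)\rho(T),\qquad\rho(T^*)=\rho(T)^*.
$$

Let $E_\alpha\in\Mar$ be the conditional expectation. Then $\rho(E_\alpha)$ is an orthogonal projection. Its image lies in $H_\alpha$, since $kE_\alpha=E_\alpha$ for $k\in\overline K_\alpha$. It fixes $H_\alpha$, since $m_\alpha(E_\alpha)=m_\alpha(1)$. Therefore $\rho(E_\alpha)=P_\alpha$.

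For $m\in\Pi(\alpha,\beta)$, let $T[m]$ be the integral operator with kernel $m_{ij}/(\mu(A_i)\mu(B_j))$ on $A_i\times B_j$. Then
$$
T[m(g)]=E_\alpha gE_\beta,\qquad T[m]\,T[n]=T[m\star n],\qquad T[m]^*=T[m^t].
$$
So we can take $\widehat\rho_{\alpha\beta}(m)=\rho(T[m])|_{H_\beta}$. \qed

\punct{The central semigroup.}
Let $E_0$ be the projection onto the constants, and put $T_s=s\cdot1+(1-s)E_0$ for $0<s\le1$. These operators are self-adjoint and central in $\Mar$, and $T_sT_{s'}=T_{ss'}$. They play the role of the central double cosets of \cite{N}. By the spectral theorem for self-adjoint semigroups,
$$
\rho(T_s)=s^{\mathcal N},
$$
where $\mathcal N\ge0$ is a self-adjoint operator whose spectral projections commute with $\rho$.

\begin{lemma}\label{l:poly}
{\rm a)} The spectrum of $\mathcal N$ consists of integers.

\sm{\rm b)} If $\xi\in H_\alpha$ and $\mathcal N\xi=n\xi$, then $\la\rho(g)\xi,\xi\ra$ is a polynomial of degree at most $n$ in the entries of $m_\alpha(g)$.
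\end{lemma}

{\sc Proof.} We use finite differences, as in Bernstein's theory of absolutely monotone functions. For $\xi\in H_\alpha$, write
$$
\la\rho(T)\xi,\xi\ra=\Phi(m_\alpha(T)),\qquad f(s)=\la s^{\mathcal N}\xi,\xi\ra.
$$
Identify the measure space $M$ with $[0,1]\times\alpha$, where the finite set $\alpha$ has weights $\mu(A_i)$, so that $A_i$ becomes the fiber over the $i$-th point. Each $m\in\Pi_\alpha$ defines a Markov operator on this finite space.

For an interval $I\subset[0,1]$, let $S(I,m)\in\Mar$ act by this operator in the second variable over $I$, and as the identity elsewhere. Operators attached to disjoint intervals commute. If the intervals $I_a$ partition $[0,1]$, then
\begin{equation}\label{eq:convex}
m_\alpha\Bigl(\prod_aS(I_a,m_a)\Bigr)=\sum_a|I_a|\,m_a.
\end{equation}
Put $R(I)=\rho\bigl(S(I,m_\alpha(E_0))\bigr)$. This is an orthogonal projection, and
\begin{equation}\label{eq:absorb}
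\rho(S(I,m))\,R(I)=R(I)\qquad\text{for all }m\in\Pi_\alpha.
\end{equation}

Partition $[0,1]$ into intervals $I_0,\dots,I_l$ of positive lengths $c_0,\dots,c_l$. By (\ref{eq:convex}),
\begin{align}
\Bigl\|\prod_{a=1}^l(1-R(I_a))\xi\Bigr\|^2
&=\sum_{J\subset\{1,\dots,l\}}(-1)^{|J|}f\Bigl(1-\sum_{a\in J}c_a\Bigr)\notag\\
&=\int_0^{c_1}\!\!\cdots\!\int_0^{c_l}f^{(l)}(1-u_1-\dots-u_l)\,du.\label{eq:diff}
\end{align}

a) Suppose that the spectral subspace of an interval $(n,n+1)$ is nonzero, where $n\ge0$ is an integer. It is a subrepresentation, so it contains a nonzero $\xi$ lying in some $H_\alpha$. For $n<x<n+1$, the product $x(x-1)\cdots(x-n-1)$ is negative. Thus $f^{(n+2)}<0$, which contradicts (\ref{eq:diff}).

\sm b) Now $f(s)=s^n\|\xi\|^2$, so (\ref{eq:diff}) vanishes for $l=n+1$. For $m,m_1,\dots,m_l\in\Pi_\alpha$, put
$$
D_a=\rho(S(I_a,m_a))-\rho(S(I_a,m)).
$$
By (\ref{eq:absorb}), $D_a=D_a(1-R(I_a))$. Hence
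$$
\bigl\la\rho(S(I_0,m))\,D_1\cdots D_l\,\xi,\xi\bigr\ra=0.
$$
By (\ref{eq:convex}), the left-hand side is the mixed difference of $\Phi$ at $m$ with increments $c_a(m_a-m)$. For $m$ in a compact subset of the relative interior of $\Pi_\alpha$, all sufficiently small increments arise in this way. So all distributional derivatives of $\Phi$ of order $n+1$ vanish in the interior. Since $\Phi$ is continuous, it is a polynomial of degree at most $n$. \qed

\punct{Proof of Theorem~\ref{th:class}.}
Let $\mathcal M_n$ be the von Neumann algebra generated by $\Ams$ in $(L^2_0)^{\otimes n}$. It contains the operators induced by $T^{\otimes n}$ for all $T\in\Mar$.

Let $Q$ be an integral operator with a bounded real kernel and $Q1=Q^*1=0$. Then $E_0+cQ\in\Mar$ for small $c$, so $Q^{\otimes n}\in\mathcal M_n$. By polarization, $\mathcal M_n$ contains all symmetrized tensor products of such operators. These span a weakly dense subspace of the commutant of $S_n$, so $\mathcal M_n$ equals this commutant. Hence the $\rho_\lambda$ with $n$ boxes are irreducible and pairwise inequivalent. Different values of $n$ are distinguished by $\mathcal N$.

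Now let $\rho$ be arbitrary. Let $H'$ be the orthogonal complement of the sum of all subrepresentations equivalent to some $\rho_\lambda$. Suppose that $H'\ne0$. By Lemma~\ref{l:poly}, there is a nonzero $\xi\in H'$ such that $\la\rho(g)\xi,\xi\ra$ is a polynomial in the functions $\la g1_{A_j},1_{A_i}\ra$. Thus
\begin{equation}\label{eq:coeff}
\la\rho(g)\xi,\xi\ra=\sum_{k=1}^l\la\tau(g)v_k,w_k\ra,
\qquad\text{where }\tau=\bigoplus_{n\ge0}(L^2_0)^{\otimes n}.
\end{equation}
The representations $\rho|_{H'}$ and $\tau$ are disjoint. So the von Neumann algebra generated by their direct sum contains $1\oplus0$. Identity (\ref{eq:coeff}) extends to this algebra by linearity and weak continuity. At $1\oplus0$ it gives $\|\xi\|^2=0$, a contradiction. \qed

\section{Property (T) and quasi-invariant measures}\label{s:cor}

The first corollary uses the list of representations. The second needs only Theorem~\ref{th:ext}.

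\punct{Proof of Corollary~\ref{cor:T}.}
We show that a failure of the statement would make $L^2_0$ amenable in the sense of Bekka \cite{Be}, and then exclude this.

Suppose that for each finite $F\subset G$ and each $\epsilon>0$ there is a representation without nonzero fixed vectors that has an $(F,\epsilon)$-invariant unit vector $v$. By Theorem~\ref{th:class}, it embeds in $L^2_0\otimes H'$ for some unitary representation $H'$. The state $\psi(Q)=\la(Q\otimes1)v,v\ra$ on bounded operators in $L^2(M)$ satisfies
$$
\psi(E_0)=0,\qquad|\psi(gQg^{-1})-\psi(Q)|\le2\epsilon\|Q\|\quad\text{for }g\in F.
$$
A weak$^*$ cluster point of these states is a $G$-invariant state $\psi$ with $\psi(E_0)=0$.

On compact operators, $\psi$ is given by a positive trace class operator that commutes with $G$ and is supported on $L^2_0$. This operator is zero, because $L^2_0$ is irreducible and infinite-dimensional.

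The norm closure of the classical pseudodifferential operators of order zero, modulo compact operators, is the algebra $C(S^*M)$ of continuous functions on the cosphere bundle. This identification commutes with diffeomorphisms. So $\psi$ defines a $G$-invariant probability measure $\nu$ on $S^*M$.

Take a convex chart $U$ in which $\omega$ has constant density. Cutting off potentials of vector fields, we can realize translations and elements of $\mathrm{SL}(d,\R)$ on sufficiently small balls by elements of $G$. Invariance under translations shows that over $U$ the measure $\nu$ is the product of $\mu$ and a finite measure on $S^{d-1}$. The latter is $\mathrm{SL}(d,\R)$-invariant, and hence zero. Thus $\nu=0$, a contradiction. \qed

\punct{Proof of Corollary~\ref{cor:sets}.}
The natural unitary representation of $\GG$ in $L^2(\nu)$ is a Borel homomorphism of Polish groups, so it is continuous. Let $g_n\in G$ tend weakly to $1$. By Theorem~\ref{th:ext}, the corresponding operators tend strongly to $1$. Conjugating the multiplication by an indicator function, we get
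\begin{equation}\label{eq:S}
\nu(S\setminus g_n^{-1}S)\to0\qquad\text{for every Borel set }S.
\end{equation}
Suppose the corollary fails. Then, for some open ball $B$, the family $S$ of infinite closed sets disjoint from $B$ has positive measure.

There is $q$ such that, for every small $r$, the manifold $M$ is covered by $q$ finite families of closed balls of radius $r$, the balls in each family being disjoint. Fix a small $\delta>0$, and select each ball independently with probability $\delta$. The expected total volume is at most $q\delta$. The probability of missing a given infinite set tends to $0$ as $r\to0$.

So for small $r$ there is a selection of volume at most $2q\delta$ such that the members of $S$ meeting it have measure at least $\nu(S)/2$. Keeping one of the $q$ families, we get a union $A$ of disjoint closed balls with
$$
\mu(A)\le2q\delta,\qquad\nu\{X\in S:X\cap A\ne\varnothing\}\ge\nu(S)/(2q).
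$$
Take an open ball $V\subset B$ of volume $3q\delta$, and a connected open set $U\supset A\cup V$ of volume less than $6q\delta$. Lemma~\ref{l:move} gives $g\in G(U)$ with $g(A)\subset V$. Then $\nu(S\setminus g^{-1}S)\ge\nu(S)/(2q)$. As $\delta\to0$, these elements tend weakly to $1$, which contradicts (\ref{eq:S}). \qed

\end{document}
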